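\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumption*}{Assumption}
\newtheorem*{convention*}{Convention}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathbf e}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}

\title[Smooth perturbations of analytic cocycles]
{Smooth perturbations of analytic quasiperiodic cocycles}
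\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over a Diophantine rotation of the circle, a simple top Lyapunov
exponent of an analytic cocycle stays simple and is H\"older continuous on a
$C^{m,\theta}$-neighborhood of the cocycle, where $m$ is determined by the
acceleration. It follows that the exponent is positive on an open and dense set of
smooth $\SL(2,\R)$-cocycles, and that it is continuous in the energy for an open and
dense set of smooth Schr\"odinger potentials.
\end{abstract}

\maketitle

\section{Introduction}

The Lyapunov exponents of a quasiperiodic linear cocycle govern its dynamics and,
in the Schr\"odinger case, the spectral theory of the associated operator. Their
response to a perturbation depends strongly on the topology in which the
perturbation is small.

For \emph{analytic} cocycles over an irrational rotation the exponents are
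continuous, by Bourgain and Jitomirskaya \cite{BJ} and Avila, Jitomirskaya, and
Sadel \cite{AJS}. Under a Diophantine condition a positive exponent of a
Schr\"odinger cocycle is H\"older continuous, by Goldstein and Schlag \cite{GS01}.
Avila \cite{A11} proved that $\SL(2,\R)$-cocycles with positive exponent are dense
in all the usual topologies, so in the analytic category they form an open and
dense set. For \emph{continuous} cocycles the picture is reversed: by Bochi's
theorem \cite{Bochi}, a generic one is uniformly hyperbolic or has exponent zero.

The smooth category is much less understood. Wang and You showed that the exponent
is discontinuous in the $C^\infty$-topology \cite{WY13} and that positivity is not
an open condition \cite{WY18}, even for rotations of bounded type. Under arithmetic
conditions, continuity holds in the Gevrey classes of order less than $2$
\cite{Klein,CGYZ} and fails in those of order greater than $2$ \cite{GWYZ}.
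Recently, Xu and Zhang \cite{XZ} constructed Gevrey potentials whose exponent is
discontinuous in the energy. The positive results in lower regularity need
additional structure, such as closeness to a constant \cite{CCYZ}, monotonicity
\cite{AK}, or a large potential which is of cosine type \cite{WZ} or is Gevrey and
nowhere flat \cite{Klein}. To our knowledge it has remained open whether the
counterexamples are exceptional. Can the positive exponent of an analytic cocycle be
destroyed by a $C^\infty$-small perturbation? Does a generic smooth cocycle have a
positive exponent? Is the exponent of a generic smooth potential continuous in the
energy?

In this paper we answer these three questions for every Diophantine rotation. The
first answer is no; see Theorem~\ref{main}, which holds for matrices of any size
and involves no large parameter. The other two answers are yes; see
Corollary~\ref{generic} and Theorem~\ref{schr}. Open sets with positive exponent can
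also be obtained from uniform hyperbolicity, by opening spectral gaps as in
\cite{HSY}. That approach does not reach the energies in the spectrum, nor the
cocycles which are not homotopic to a constant.

The layout of our induction follows the proof of Bronshtein's theorem by Parusi\'nski and
Rainer \cite{PR}. They split a polynomial according to the clusters of its roots,
on an interval whose length is adapted to these roots, and they isolate a list of
estimates which passes from the polynomial to its factors. Smoothness enters through
Taylor's formula, to an order given by the degree. We treat in an analogous way the
determinants of finite sections of the cocycle, as functions of the complexified
phase. Our induction does not terminate, but the total degree of the clusters never
increases. A cluster of degree $m$ costs a factor of about $r^{-m}$ at scale $r$,
and a Taylor remainder of size $r^{m+\theta}$ is therefore harmless at every scale.

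Several other ingredients have precedents in the analytic theory. Resonant phases
were followed through a multiscale analysis by Bourgain \cite{B00}, and for general
analytic potentials at large coupling by Cao, Shi, and Zhang \cite{CSZ}. The idea of
bounding a local number of zeros by a global one, which starts our induction, is due
to Goldstein and Schlag \cite{GS08}; the relation with the acceleration was found by
Han and Schlag \cite{HS}. Our H\"older exponent is the one known for analytic
Schr\"odinger cocycles from these two papers; on its sharpness see \cite{YY}. We do
not know whether the number of derivatives in Theorem~\ref{main} is optimal, and we
prove nothing for Liouville rotations or for several frequencies.

\begin{convention*}
The letter $C$ stands for constants, not always the same, which may depend on the
analytic cocycle, the rotation, and the class of smoothness. They do not depend on
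the scale parameters $n$ and $s$ introduced below.
\end{convention*}

\section{The stability theorem}

Let $\T=\R/\Z$. Throughout the paper $\alpha$ is \emph{Diophantine}: there are
$\gamma>0$ and $\tau\ge1$ with
\begin{equation}\label{DC}
 \dist(j\alpha,\Z)\ge\gamma|j|^{-\tau},\qquad j\in\Z\setminus\{0\}.
\end{equation}
A \emph{cocycle} is a continuous map $A:\T\to\GL(d,\C)$. Its iterates are
$A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$, and its Lyapunov exponents
$L_1(A)\ge\dots\ge L_d(A)$ are given by
\[
 L_1(A)+\dots+L_j(A)=\lim_{n\to\infty}\frac1n\int_\T\log\|\wedge^jA_n(x)\|\,dx .
\]
The limit is also the infimum over $n$. Hence these sums are upper semicontinuous
in the $C^0$-topology.

If $A$ is analytic, then $\lambda(y):=L_1(A(\cdot+iy))$ is defined and convex for
small real $y$. We put
\[
 \kappa(A):=\lim_{y\to0^+}\frac{\lambda(y)+\lambda(-y)-2\lambda(0)}{2\pi y}<\infty .
\]
For $\SL(2,\R)$-cocycles, $\kappa(A)$ is twice the \emph{acceleration} of Avila
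\cite{A15}. As usual, $C^{m,\theta}$ is the space of $C^m$-maps whose $m$th
derivative is H\"older continuous with exponent $\theta$.

\begin{theorem}\label{main}
Let $A:\T\to\GL(d,\C)$, $d\ge2$, be analytic with $L_1(A)>L_2(A)$. Let $m\ge1$ be an
integer with $m\ge\kappa(A)$, and let $0<\theta\le1$. Then $A$ has a neighborhood
$\cU$ in $C^{m,\theta}(\T,\GL(d,\C))$ on which $L_1>L_2$. Moreover, for every
$0<\beta<1/m$ there is a constant $C_\beta$ such that
\begin{equation}\label{holder}
 |L_1(B)-L_1(B')|\le C_\beta\,\|B-B'\|_{C^0}^{\beta},\qquad B,B'\in\cU .
\end{equation}
\end{theorem}

Without a gap between the exponents we still obtain continuity.

\begin{corollary}\label{cont}
For every analytic $A:\T\to\GL(d,\C)$ there is a finite $k$ such that
$L_1,\dots,L_d$ are continuous at $A$ in the $C^k$-topology.
\end{corollary}

\begin{proof}
Let $L^j=L_1+\dots+L_j$. Both $L^0=0$ and $L^d=\int\log|\det|$ are continuous. If
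$L_j(A)>L_{j+1}(A)$, then Theorem~\ref{main} applies to $\wedge^jA$, and $L^j$ is
$C^k$-continuous at $A$ for large $k$. Between two consecutive indices of these
kinds $j\mapsto L^j(A)$ is affine, whereas $j\mapsto L^j(B)$ is concave for every
$B$. So each remaining $L^j$ is lower semicontinuous at $A$. It is also upper
semicontinuous.
\end{proof}

\begin{corollary}\label{generic}
There is an open and dense subset of $C^\infty(\T,\SL(2,\R))$ on which $L_1$ is
positive and locally H\"older continuous. It contains every analytic cocycle with
$L_1>0$.
\end{corollary}

\begin{proof}
Here $L_2=-L_1$. Take the union of the neighborhoods which Theorem~\ref{main}
assigns to the analytic cocycles with $L_1>0$. By \cite{A11} these cocycles are
dense among the analytic ones, and hence in $C^\infty(\T,\SL(2,\R))$.
\end{proof}

For a continuous potential $v:\T\to\R$ consider the operators
\[
 (H_{v,x}\psi)_j=\psi_{j+1}+\psi_{j-1}+v(x+j\alpha)\psi_j
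\]
on $\ell^2(\Z)$. Their spectrum $\Sigma_v$ does not depend on $x$. We write
\[
 A^{E,v}=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix},\qquad L(E,v)=L_1(A^{E,v}).
\]
By Johnson's theorem \cite{J}, $A^{E,v}$ is uniformly hyperbolic if and only if
$E\notin\Sigma_v$.

\begin{example*}
Let $v_0(x)=2\mu\cos2\pi x$ with any $\mu>1$. For every $E$ we have
$L(E,v_0)\ge\log\mu$ and $\kappa(A^{E,v_0})\le2$; see \cite{A15}. By
Theorem~\ref{main} and compactness in $E$, every $v$ which is $C^{2,\theta}$-close
to $v_0$ has a positive exponent at all energies.
\end{example*}

Avila \cite{A15} showed that the spectrum of a typical analytic potential consists
of two separated parts, one with zero and one with positive exponent.
Theorem~\ref{main} allows us to carry this over to smooth potentials.

\begin{theorem}\label{schr}
There is an open and dense set $\cV\subseteq C^\infty(\T,\R)$ such that:
\begin{enumerate}
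\item $L$ is continuous on $\R\times\cV$.
\item For $v\in\cV$ the sets $\{E\in\Sigma_v:L(E,v)=0\}$ and
$\{E\in\Sigma_v:L(E,v)>0\}$ are both compact.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

Intervals are finite intervals of integers, and the length $|I|$ is the number of
elements. We put $\T_\rho=\{z\in\C/\Z:|\operatorname{Im}z|\le\rho\}$. A \emph{disc}
is a closed disc in $\C/\Z$ of radius less than $1/2$, possibly a single point. Two
small discs which meet lie in a disc whose radius is at most the sum of their radii.

\subsection{Cocycles as tridiagonal matrices}\label{ssec:T}

Fix a unit vector $\ee\in\C^d$. Let $P$ be the orthogonal projection onto $\C\ee$
and $P^\perp=1-P$. To a bounded sequence $(M_j)_{j\in\Z}$ of $d\times d$ matrices we
associate the operator $T$ on $\ell^2(\Z,\C^d)$ given by
\begin{equation}\label{defT}
 (Tw)_j=u_{j+1}-M_ju_j,\qquad\text{where } u_j=Pw_j+P^\perp w_{j-1}.
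\end{equation}
It is block tridiagonal. Since $w\mapsto u$ is unitary, $\|T\|\le C_0$ for any
$C_0\ge1+\sup\|M_j\|$. For a finite set $I\subset\Z$ let $1_I$ be the coordinate
projection, $T_I$ the compression of $T$ to $I$, and $G_I=T_I^{-1}$, extended by
zero when convenient. A bound for $G_I$ includes the assertion that it exists. If
$I=[a,a')$, the sequences $w$ supported in $I$ correspond to the sequences
$(u_a,\dots,u_{a'})$ with $P^\perp u_a=0$ and $Pu_{a'}=0$. We write
\[
 M_{j,k}=M_{j-1}\cdots M_k\quad(j\ge k),\qquad
 f_I=\langle M_{a',a}\ee,\ee\rangle .
\]

\begin{lemma}\label{lem:T}
Let $I=[a,a')$ with $|I|\ge2$.
\begin{enumerate}
\item $\det T_I=\pm f_I$, where the sign depends only on $|I|$ and $d$.
\item Let $g,\epsilon>0$ and $f_I\ne0$. If
$\|M_{j,k}\|\le C_*e^{(g+\epsilon)(j-k)}$ and
$\|\wedge^2M_{j,k}\|\le C_*e^{\epsilon(j-k)}$ for all $j\ge k$, then
\[
 \|G_I(j,k)\|\le C(C_*,g)\,|f_I|^{-1}e^{(g+\epsilon)|I|-g|j-k|}.
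\]
\item Let $f_I\neq0$, and let $(M_j')$ satisfy $\|M_j'-M_j\|\le\eta$ and
$1+\|M_j'\|\le C_0$. If $\mu_1\ge\dots\ge\mu_{d|I|}$ are the singular values of
$T_I$, then
\[
 \|M'_{a',a}\|\le(C_0\|G_I\|)^{2d}\,|f_I|\prod_{k}\Big(1+\frac{\eta}{\mu_k}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the linear map
\[
 (u_a,\dots,u_{a'})\mapsto\big(P^\perp u_a+Pu_{a'},\ (u_{j+1}-M_ju_j)_{j\in I}\big).
\]
After a permutation of the coordinates it is block triangular with diagonal blocks
$1$ and $T_I$. After the unipotent change to the coordinates $u_a$ and
$(u_{j+1}-M_ju_j)_{j\in I}$ it is block triangular with diagonal blocks
$P^\perp+PM_{a',a}$ and $1$. Finally, $\det(P^\perp+PM_{a',a})=f_I$.

(2) The solution of $u_{j+1}-M_ju_j=\delta_{jk}\xi$, $|\xi|=1$, with
$P^\perp u_a=Pu_{a'}=0$ is
\[
 u_j=-f_I^{-1}\langle M_{a',k+1}\xi,\ee\rangle M_{j,a}\ee+1_{j>k}\,M_{j,k+1}\xi .
\]
For $j\le k$ this gives $|f_Iu_j|\le\|M_{a',k+1}\|\|M_{j,a}\|$. For $j>k$ put
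$\xi_1=M_{j,a}\ee$, $\xi_2=M_{j,k+1}\xi$, and
$\varphi=\langle M_{a',j}\,\cdot\,,\ee\rangle$. Then
$f_Iu_j=\varphi(\xi_1)\xi_2-\varphi(\xi_2)\xi_1$, whence
\[
 |f_Iu_j|\le\|\varphi\|\,|\xi_1\wedge\xi_2|
 \le\|M_{a',j}\|\,\|\wedge^2M_{j,k+1}\|\,\|M_{k+1,a}\|.
\]
Insert the hypotheses and use $w_j=Pu_j+P^\perp u_{j+1}$.

(3) There are unitary matrices $V,W$ with
$\|M'_{a',a}\|=|\langle WM'_{a',a}V\ee,\ee\rangle|$. Replace $M'_a$ by $M'_aV$ and
$M'_{a'-1}$ by $WM'_{a'-1}$, and let $T'$ be the operator of the resulting sequence.
By (1), $\|M'_{a',a}\|=|\det T'_I|$. The difference $T'_I-T_I$ is the sum of a
matrix of norm at most $\eta$ and a matrix of rank at most $2d$. So the $(k+2d)$th
singular value of $T'_I$ is at most $\mu_k+\eta$, and
\[
 |\det T'_I|\le C_0^{2d}\prod_{k\le d|I|-2d}(\mu_k+\eta)
 \le(C_0\|G_I\|)^{2d}\prod_k(\mu_k+\eta).
\]
Since $\prod_k\mu_k=|f_I|$, this is the claim.
\end{proof}

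Given a continuous matrix function $B$ on $\T_\rho$, we apply this construction to
$M_j=B(z+j\alpha)$ and write $T_I(z)$, $G_I(z)$, $f_I(z)$. Up to a shift of the
indices,
\begin{equation}\label{cov}
 T_{h+I}(z)=T_I(z+h\alpha),\qquad h\in\Z .
\end{equation}

\subsection{Splitting of determinants}

For a block matrix $Y$ indexed by a finite subset of $\Z$ and for $\ell\ge1$ let
\[
 \|Y\|_\ell=\max_{|t|\le1/\ell}\big\|\big(e^{t(j-k)}Y(j,k)\big)_{j,k}\big\|,
\]
with $t$ real. This norm is submultiplicative, nonincreasing in $\ell$, and at
least $\|Y\|$. On a direct sum it is the maximum over the summands. If the indices
lie in an interval of length at most $\ell$, then $\|Y\|_\ell\le e\|Y\|$. Moreover,
\begin{equation}\label{norm}
 \|Y(j,k)\|\le\|Y\|_\ell\,e^{-|j-k|/\ell},\qquad
 \|Y\|_\ell\le\sum_{h\in\Z}e^{|h|/\ell}\max_{j-k=h}\|Y(j,k)\| .
\end{equation}

The next lemma takes the place of the factorization of a polynomial.

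\begin{lemma}\label{split}
There is $C_1=C_1(C_0)\ge1$ with the following property. Let $K,\ell\ge2$ and
$\ell'\ge2\ell$, and let $b\ge C_1\ell\log(K\ell)$ be an integer. Let $J_\nu$ be
disjoint subintervals of an interval $I$, each of length at most $\ell'$. Let
$S_\nu\subset J_\nu$ be nonempty intervals such that $J_\nu\setminus S_\nu$ consists
of two intervals of length at least $2b$, and put $S=\bigcup S_\nu$. Suppose that
\[
 \|G_{I\setminus S}\|_\ell\le K,\qquad\|G_{J_\nu\setminus S_\nu}\|_\ell\le K,
 \qquad\|G_{J_\nu}\|\le K .
\]
Then $\|G_I\|_{\ell'}\le8K$, and
\begin{equation}\label{factor}
 \det T_I\cdot\det(1+Y)=\det T_{I\setminus S}\,
 \prod_\nu\frac{\det T_{J_\nu}}{\det T_{J_\nu\setminus S_\nu}}
\end{equation}
for a matrix $Y$ with $\|Y\|\le1/2$ which depends continuously on $T$.
\end{lemma}

\begin{proof}
Let $\chi_\nu$ be the projection onto the sites within distance $b$ of $S_\nu$, and
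let $\chi=1_I-\sum\chi_\nu$. The matrix
$\Pi=G_{I\setminus S}\chi+\sum G_{J_\nu}\chi_\nu$ satisfies
$\|\Pi\|_{\ell'}\le K+eK\le4K$ and $T_I\Pi=1+Q$, where
\[
 Q=1_STG_{I\setminus S}\chi+\sum_\nu1_{I\setminus J_\nu}TG_{J_\nu}\chi_\nu .
\]
The entries of the first term vanish for $|j-k|\le b$ and are bounded by
$CKe^{-|j-k|/\ell}$. By \eqref{norm} this term has $\|\cdot\|_{\ell'}$-norm at most
$CK\ell e^{-b/(2\ell)}$.

Let $\partial J_\nu$ be the set of the two extreme points of $J_\nu$. The second
term is the product of a tridiagonal matrix with entries bounded by $C_0$ and the
direct sum of the matrices $1_{\partial J_\nu}G_{J_\nu}\chi_\nu$. By the resolvent
identity and $T1_{S_\nu}=\chi_\nu T1_{S_\nu}$,
\[
 1_{\partial J_\nu}G_{J_\nu}\chi_\nu
 =1_{\partial J_\nu}G_{J_\nu\setminus S_\nu}\chi_\nu\,
 \big(1-T1_{S_\nu}G_{J_\nu}\chi_\nu\big).
\]
The support of $\chi_\nu$ has distance at least $b$ from $\partial J_\nu$, so this
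matrix has norm at most $CK^2\ell e^{-b/\ell}$. Altogether,
\begin{equation}\label{Q}
 \|Q\|_{\ell'}\le CK^2\ell\,(K\ell)^{-C_1/2}.
\end{equation}
For large $C_1$ we obtain $G_I=\Pi(1+Q)^{-1}$, $\|G_I\|_{\ell'}\le8K$, and
$\|G_I-\Pi\|\le8K\|Q\|$.

The compression of $\Pi$ to $S$ is $F=\bigoplus F_\nu$, where $F_\nu$ is the
compression of $G_{J_\nu}$ to $S_\nu$. The inverse of $F_\nu$ is the Schur
complement $T_{S_\nu}-1_{S_\nu}TG_{J_\nu\setminus S_\nu}T1_{S_\nu}$. Hence
$\|F^{-1}\|\le CK$ and $\det F_\nu=\det T_{J_\nu\setminus S_\nu}/\det T_{J_\nu}$.
Likewise the compression of $G_I$ to $S$ has determinant
$\det T_{I\setminus S}/\det T_I$. Writing this compression as $F(1+Y)$ we get
\eqref{factor}, and $\|Y\|\le CK^2\|Q\|\le1/2$ by \eqref{Q} if $C_1$ is large.
\end{proof}

If $f$ is continuous and has no zero on the boundary of a disc $D$, we denote by
$\deg(f,D)$ its winding number along $\partial D$. It vanishes if $f$ is continuous
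and zero-free on $D$, and it is the number of zeros in $D$ if $f$ is holomorphic.
For continuous matrix functions $H$ and $H'$, the linear homotopy gives
\begin{equation}\label{rouche}
 \deg(\det H',D)=\deg(\det H,D)\quad\text{if }\|H^{-1}(H'-H)\|<1\text{ on }\partial D.
\end{equation}

\begin{lemma}\label{maxp}
Let $H$ be a matrix function which is holomorphic near a disc $D$ of radius at most
$R$, and suppose that $\|H^{-1}\|\le K$ on $\partial D$. Then
\[
 \|H(z)^{-1}\|\le K\prod_\zeta\frac{2R}{|z-\zeta|},\qquad z\in D,
\]
where $\zeta$ runs through the zeros of $\det H$ in $D$, with multiplicity.
\end{lemma}

\begin{proof}
By Cramer's rule $H(z)^{-1}\prod_\zeta(z-\zeta)$ is holomorphic on $D$. Apply the
maximum principle.
\end{proof}

\subsection{Subharmonic estimates}

Let $A$ be holomorphic and invertible near $\T_{y_0}$. We put
\[
 \sigma=\frac1{4\tau+8},\qquad\Lambda_n=\int_\T\log\|A_n(x)\|\,dx\ \ge\ nL_1(A).
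\]
Estimates of the following kind go back to \cite{BG,GS01,GS08}.

\begin{lemma}\label{upper}
If $n^{-4\sigma}\le y\le y_0$, then $\log\|A_n\|\le\Lambda_n+Cny$ on $\T_y$.
\end{lemma}

\begin{proof}
The function $u=\log\|A_n\|$ is continuous and subharmonic, and $|u|\le Cn$ on
$\T_{y_0}$. From $A_n(x+\alpha)A(x)=A(x+n\alpha)A_n(x)$ we get
$|u(x+\alpha)-u(x)|\le C$. By \eqref{DC}, the Fourier coefficients of $u|_\T$
satisfy $|\hat u(j)|\le C|j|^\tau$ for $j\ne0$. Let $U$ be the Poisson extension of
$u|_\T$ to both sides of $\T$. Then $|U|\le Cn$ and
\[
 U(x\pm iy)\le\Lambda_n+C\sum_{j\ne0}|j|^\tau e^{-2\pi|j|y}
 \le\Lambda_n+Cy^{-\tau-1}\le\Lambda_n+Cny .
\]
The maximum principle on each half of $\T_{y_0}$ gives
$u\le U+Cn|\operatorname{Im}z|$. So the claim holds on $\partial\T_y$, and hence on
$\T_y$.
\end{proof}

\begin{lemma}\label{lower}
For large $n$ there are a unit vector $\ee$ and a set $X\subset\C/\Z$ of at most
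$Cn$ points such that
\[
 \log|\langle A_n(z)\ee,\ee\rangle|\ge nL_1(A)-Cn^{1-\sigma}
 \quad\text{if } |\operatorname{Im}z|\le n^{-2\sigma},\ \dist(z,X)\ge e^{-n^\sigma}.
\]
\end{lemma}

\begin{proof}
For a matrix $M\neq0$, the function $\xi\mapsto\langle M\xi,\xi\rangle$ is a
quadratic polynomial on the unit ball of $\C^d=\R^{2d}$, and its modulus reaches
$\|M\|/2$. By the Remez inequality \cite{BrG}, the set where the modulus is at most
$t\|M\|$ has measure at most $Ct^{1/2}$. So the mean of
$\log|\langle M\xi,\xi\rangle|$ over the ball is at least $\log\|M\|-C$. By Fubini's
theorem and homogeneity there is a unit vector $\ee$ such that
$f=\langle A_n\ee,\ee\rangle$ satisfies $\int_\T\log|f|\ge\Lambda_n-C$.

Let $\rho=n^{-2\sigma}$. Lemma~\ref{upper} gives
$\log|f|\le\Lambda_n+Cn^{1-4\sigma}$ on $\T$. Hence every arc of length $\rho$
contains a point $x_0$ with $\log|f(x_0)|\ge\Lambda_n-Cn^{1-2\sigma}$. It also gives
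$\log|f|\le\Lambda_n+Cn^{1-2\sigma}$ on $\T_{8\rho}$. By Jensen's formula, $f$ has at
most $Cn^{1-2\sigma}$ zeros in $|z-x_0|<4\rho$. Thus the set $X$ of its zeros in
$\T_{2\rho}$ has at most $Cn$ points.

Let $f_0$ be the quotient of $f$ by the Blaschke product of its zeros in
$|z-x_0|<4\rho$. Harnack's inequality yields
$\log|f_0(z)|\ge\Lambda_n-Cn^{1-2\sigma}$ for $|z-x_0|\le2\rho$. If moreover
$z\in\T_\rho$ and $\dist(z,X)\ge e^{-n^\sigma}$, then each Blaschke factor has
modulus at least $e^{-n^\sigma}$ at $z$. Since the discs $|z-x_0|\le2\rho$ cover
$\T_\rho$, the lemma follows.
\end{proof}

\subsection{An application of Taylor's formula}

For a matrix function $F\in C^{m,\theta}(\T)$ we use the standard almost analytic
extension
\[
 \tilde F(x+iy)=\sum_{j=0}^mF^{(j)}(x)\frac{(iy)^j}{j!}.
\]
It is continuous, and it is bounded by $C\|F\|_{C^{m,\theta}}$ on $\T_1$.

\begin{lemma}\label{taylor}
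Let $F_{x_0}$ be the Taylor polynomial of $F$ of degree $m$ at $x_0\in\R$. Then
\[
 \|\tilde F(z)-F_{x_0}(z)\|\le C\|F\|_{C^{m,\theta}}|z-x_0|^{m+\theta}.
\]
\end{lemma}

\begin{proof}
We have $F_{x_0}(x+iy)=\sum_{j\le m}F_{x_0}^{(j)}(x)(iy)^j/j!$, and Taylor's formula
gives
$\|F^{(j)}(x)-F_{x_0}^{(j)}(x)\|\le C\|F\|_{C^{m,\theta}}|x-x_0|^{m+\theta-j}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Normalizations}

Multiplying all cocycles by one positive constant does not change $\kappa(A)$. So
we may suppose that
\[
 g:=L_1(A)=-L_2(A)>0 .
\]
Fix $0<y_0\le1$ such that $A$ is holomorphic and invertible near $\T_{y_0}$, and let
$C_0=2+\sup_{\T_{y_0}}\|A\|$. This fixes $C_1$. All matrix functions $B$ below are
bounded by $C_0-1$.

Apply Lemma~\ref{upper} to $A$ and to $\wedge^2A$ for one large $n$, and use
submultiplicativity. We find $y_1>0$ such that, with $\epsilon=g/20$,
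\begin{equation}\label{growth}
 \|A_j(z)\|\le Ce^{(g+\epsilon)j},\qquad\|\wedge^2A_j(z)\|\le Ce^{\epsilon j},
 \qquad z\in\T_{y_1},\ j\ge0 .
\end{equation}

\subsection{The inductive assumption}

We shall describe the matrices $T_I(z)$ by two objects. The first is a finite
multiset $X\subset\C/\Z$, whose points play the role of roots. The second is a set
$\cC\subseteq\C/\Z$ of phases at which an orbit may be cut.

Let $0<r<\rho<1/4$ and $K\ge2$, and let $\ell\ge2$ be an integer. A pair
$(z,j)\in(\C/\Z)\times\Z$ is \emph{resonant} if $\dist(z+j\alpha,X)<r$. A set
$I\subset\Z$ is \emph{resonant at $z$} if $(z,j)$ is resonant for some $j\in I$. An
integer $j$ is a \emph{cut} for a disc $D$ if $D+j\alpha\subseteq\cC$. An interval
$[a,a')$ is \emph{admissible} for $D$ if $a$ and $a'$ are cuts for $D$ and
$a'-a\ge\ell$.

\begin{assumption*}
A continuous matrix function $B$ on $\T_\rho$ satisfies the Assumption with data
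$(X,\cC)$ and parameters $(\rho,r,\ell,K)$ if the following holds for all discs
$D\subset\T_\rho$ and all $z\in\T_\rho$.
\begin{enumerate}
\item[(A.1)] Every interval of length $\ell$ contains a cut for $D$.
\item[(A.2)] If $I$ is admissible for $\{z\}$ and not resonant at $z$, then
$\|G_I(z)\|_\ell\le K$.
\item[(A.3)] If $I$ is admissible for $D$ and not resonant at any point of
$\partial D$, then
\[
 \deg(\det T_I,D)=\#\{(\zeta,j)\in X\times I:\ \zeta-j\alpha\in D\}.
\]
\end{enumerate}
\end{assumption*}

\subsection{Clusters}\label{ssec:clusters}

Suppose that (A.1) and (A.2) hold. Let $p\ge\max\{|X|,1\}$, $b$, and $\ell'$ be
integers, and let $R$, $r'$, and $K'$ be positive numbers, such that
\begin{gather}
 r'\le r\le R/3,\qquad10pR\le\rho,\qquad K'\ge32K(2pR/r')^m,\label{P1}\\
 b\ge C_1\ell\log(K'\ell),\qquad\ell'\ge12pb,\label{P2}\\
 \dist(j\alpha,\Z)>4pR\quad\text{for }0<|j|\le2\ell'.\label{P3}
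\end{gather}

The group $\Z$ acts on $(\C/\Z)\times\Z$ by $h\cdot(z,j)=(z-h\alpha,j+h)$, and the
set of resonant pairs is invariant. A \emph{cylinder} is the product of a disc and
an interval. We start with the list of cylinders
\[
 \{|z-\zeta|\le R\}\times[-4b,4b],\qquad\zeta\in X .
\]
Whenever a member $Z$ of the list meets a translate $h\cdot Z'$ of another member,
we replace the two by one cylinder which contains $Z\cup h\cdot Z'$. We choose it so
that its radius and its length are at most the sums of those of $Z$ and $Z'$.

The process ends with at most $p$ cylinders $Z_c=D_c\times\hat J_c$, which we call
\emph{clusters}. The sum of their radii is at most $pR$, the sum of their lengths is
at most $9pb$, and $[-4b,4b]\subseteq\hat J_c$. By \eqref{P3} no cluster meets a
nontrivial translate of itself. So \emph{the sets $h\cdot Z_c$ are pairwise
disjoint}.

We call $c$ \emph{relevant} if $D_c$ meets $\T_r$. Then
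$D_c\subset\T_{3pR}\subset\T_\rho$. For relevant $c$ write
$\hat J_c=[\hat a,\hat a']$. Since $b\ge\ell$, by (A.1) there are cuts for $D_c$
\begin{align*}
 a_1&\in[\hat a,\hat a+b),& a_2&\in[\hat a+3b,\hat a+4b),\\
 a_3&\in(\hat a'-4b,\hat a'-3b],& a_4&\in(\hat a'-b,\hat a'].
\end{align*}
We put $J_c=[a_1,a_4)$ and $S_c=[a_2,a_3)$. Then $0\in S_c$, and the two components
of $J_c\setminus S_c$ have length at least $2b$. They are admissible for $D_c$, and
so is $J_c$.

\begin{lemma}\label{cluster}
Every resonant pair $(z,j)$ lies in exactly one set $h\cdot Z_c$. For these $h$ and
$c$, every disc $D\ni z$ of radius at most $R/3$ satisfies $D+h\alpha\subseteq D_c$.
If $c$ is relevant, then $j\in h+S_c$.
\end{lemma}

\begin{proof}
Let $\zeta\in X$ be within $r\le R/3$ of $z+j\alpha$. Then $D\times[j-4b,j+4b]$ is
contained in the translate by $j$ of the initial cylinder of $\zeta$. That translate
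lies in one of the disjoint sets $h\cdot Z_c$. It remains to note that
$S_c\supseteq[\hat a+4b,\hat a'-4b]$.
\end{proof}

In particular, for relevant $c$, the set $J_c\setminus S_c$ is not resonant anywhere
on $D_c$, and $J_c$ is not resonant anywhere on $\partial D_c$. By (A.2) we may
define the \emph{degree} of the cluster,
\[
 m_c:=\deg(\det T_{J_c},D_c).
\]
From now on sums and unions over $c$ extend over the relevant clusters.

\begin{lemma}\label{degree}
If (A.3) holds, then $\sum_cm_c\le|X|$.
\end{lemma}

\begin{proof}
By (A.3), $m_c$ counts pairs $(\zeta,j)\in X\times J_c$ for which
$(\zeta,0)\in(-j)\cdot Z_c$. Since the translates are disjoint, each element of $X$
occurs for at most one pair $(c,j)$.
\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{step}
Let $B$ satisfy (A.1) and (A.2), and let \eqref{P1}--\eqref{P3} hold. Suppose that
$\sum_cm_c\le m$, and that for each relevant $c$ there is a matrix function $H_c$,
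holomorphic near $D_c$, with
\begin{equation}\label{approx}
 \|H_c-T_{J_c}\|\le1/K'\quad\text{on }D_c .
\end{equation}
Then $B$ satisfies the Assumption with parameters $(r,r',\ell',K')$ and data
$(X',\cC')$ such that $|X'|\le m$ and $\cC'\subseteq\cC$.
\end{proposition}

\begin{proof}
The words old and new refer to the two sets of data and parameters.

At the points of $D_c$ where $J_c$ is not resonant, (A.2) and \eqref{approx} give
$\|H_c^{-1}\|\le2K$. This applies on $\partial D_c$. By \eqref{rouche}, the multiset
$X_c$ of zeros of $\det H_c$ in $D_c$ has $m_c$ elements, so $0\le m_c\le m$.
Moreover,
\begin{equation}\label{zerosres}
 J_c\text{ is resonant, in the old sense, at every point of }X_c .
\end{equation}
Lemma~\ref{maxp}, \eqref{P1}, and \eqref{approx} show that
\begin{equation}\label{block}
 \|H_c(z)^{-1}\|\le K'/16,\qquad\|G_{J_c}(z)\|\le K'/8
 \qquad\text{if }z\in D_c,\ \dist(z,X_c)\ge r' .
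\end{equation}
Let $X'$ be the union of the $X_c$, with multiplicities added, and let
\[
 \cC'=\cC\setminus\bigcup_c\bigcup_{j\in J_c}(D_c+j\alpha).
\]
Fix a disc $D\subset\T_r$. Its radius is at most $r\le R/3$.

\emph{Proof of (A.1).} Let $W$ be an interval of length $\ell'$. An old cut for $D$
is a new cut unless it lies in a set $h+J_c$ such that $D+h\alpha$ meets $D_c$. If
two such sets with the same $c$ meet $W$, then the two values of $h$ differ by an
integer $j$ with $|j|\le2\ell'$ and $\dist(j\alpha,\Z)\le2pR+2r$. By \eqref{P3} they
coincide. So we have to remove from $W$ at most $p$ intervals of total length at most
$9pb$. At least $3pb$ points remain, and they form at most $p+1$ intervals. One of
these has length at least $b\ge\ell$ and contains an old cut.

\emph{Decomposition of admissible intervals.} Let $I$ be admissible for $D$ in the
new sense, and put
\[
 \cN=\{(c,h):\ h\in I,\ D+h\alpha\subseteq D_c\},\qquad
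 S=\bigcup_{(c,h)\in\cN}(h+S_c).
\]
If $D+h\alpha\subseteq D_c$, then $c$ is relevant and $h+J_c$ contains no new cut
for $D$. So $h+J_c$ lies in $I$ as soon as it meets $I$. Since $0\in J_c$, the
intervals $h+J_c$, $(c,h)\in\cN$, lie in $I$. They are disjoint, because
$D\times(h+J_c)\subseteq h\cdot Z_c$.

If $(z,j)\in D\times I$ is resonant in the old sense, Lemma~\ref{cluster} gives $c$
and $h$ with $D+h\alpha\subseteq D_c$ and $j\in h+S_c$. Then $h+J_c\subseteq I$, so
$(c,h)\in\cN$ and $j\in S$. Hence the components of $I\setminus S$ are not resonant
anywhere on $D$, and they are admissible for $D$, both in the old sense. The same is
true of the components of $h+(J_c\setminus S_c)$. As $T$ is tridiagonal, the old
(A.2) gives
\begin{equation}\label{outer}
 \|G_{I\setminus S}\|_\ell\le K,\qquad\|G_{h+(J_c\setminus S_c)}\|_\ell\le K
 \qquad\text{on }D,\quad(c,h)\in\cN .
\end{equation}

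\emph{Proof of (A.2).} Let $z\in D$ be a point at which $I$ is not resonant in the
new sense. Then $\dist(z+h\alpha,X_c)\ge r'$ for $(c,h)\in\cN$, so
$\|G_{h+J_c}(z)\|\le K'/8$ by \eqref{cov} and \eqref{block}. In view of \eqref{P2}
and \eqref{outer}, Lemma~\ref{split} applies with $K'/8$ in place of $K$. It yields
$\|G_I(z)\|_{\ell'}\le K'$. The case $D=\{z\}$ is (A.2).

\emph{Proof of (A.3).} Suppose that $I$ is not resonant in the new sense anywhere on
$\partial D$. Then \eqref{factor} holds along $\partial D$. The factor $\det(1+Y)$
has winding number zero by \eqref{rouche}, and the determinants of the matrices in
\eqref{outer} have no zeros on $D$. Therefore
\[
 \deg(\det T_I,D)=\sum_{(c,h)\in\cN}\deg(\det T_{J_c},D+h\alpha)
 =\sum_{(c,h)\in\cN}\#\big(X_c\cap(D+h\alpha)\big),
\]
where the second equality follows from \eqref{rouche}, \eqref{approx}, and
\eqref{block}. If $h\in I$ and $D+h\alpha$ contains a point of $X_c$, then
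$D+h\alpha\subseteq D_c$ by \eqref{zerosres} and Lemma~\ref{cluster}. So the last sum
may be extended over all $c$ and all $h\in I$. This is (A.3).
\end{proof}

\subsection{Choice of the scales}

For a large integer $n$ we put $q=n^\sigma$, $p=n^2$, and, for $s\ge0$,
\begin{gather*}
 r_s=e^{-(s+1)^2q},\qquad R_s=n^{20}r_s,\qquad\rho_0=n^{-2\sigma},\qquad
 \rho_{s+1}=r_s,\\
 \ell_s=(n+s)^{7(s+1)},\qquad b_s=(n+s)^4\ell_s,\qquad K_s=e^{gn+sq}\,r_s^{-m}.
\end{gather*}
If $n$ is large, then \eqref{P1}--\eqref{P3} hold for all $s\ge0$ with
\[
 (\rho,r,\ell,K)=(\rho_s,r_s,\ell_s,K_s),\qquad
 (R,b,r',\ell')=(R_s,b_s,r_{s+1},\ell_{s+1}),
\]
and with $K'=K_{s+1}$ or $K'=K_{s+1}/2$. Indeed, \eqref{P1} holds because $e^q$
exceeds every fixed power of $n$. For \eqref{P2} note that
$\log(K_{s+1}\ell_s)\le C(n+s)^3$ and $\ell_{s+1}\ge(n+s)^7\ell_s$. Finally,
\eqref{P3} follows from \eqref{DC} and $\log\ell_{s+1}\le C(s+1)^2\log n$.

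\subsection{The analytic cocycle satisfies the Assumption}

Let $\ee$ and $X_0:=X$ be given by Lemma~\ref{lower}, so that $|X_0|\le p$. This
vector $\ee$ is used in \eqref{defT} for the rest of the proof. Let $\cC_0=\C/\Z$.
In this subsection $T$ is the operator of the holomorphic function $A$.

\begin{lemma}\label{zero}
For large $n$, $A$ satisfies (A.1) and (A.2) with data $(X_0,\cC_0)$ and parameters
$(\rho_0,r_0,\ell_0,K_0)$.
\end{lemma}

\begin{proof}
Every integer is a cut. Let $z\in\T_{\rho_0}$, and let $I$ be an interval with
$|I|\ge\ell_0$ which is not resonant at $z$. By Lemma~\ref{lower}, \eqref{growth},
and Lemma~\ref{lem:T}(2), every subinterval $U\subseteq I$ of length $n$ satisfies
\[
 \|G_U(j,k)\|\le e^{gn/10-g|j-k|}.
\]
For $k\in I$ choose such a subinterval $U_k\ni k$ with
$\dist(k,I\setminus U_k)\ge n/3$, and put $\Pi=\sum_kG_{U_k}1_{\{k\}}$. Then
$T_I\Pi=1+Q$, where $\|Q(j,k)\|\le Ce^{gn/10-gn/3}$. The entries of $\Pi$ and $Q$
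vanish for $|j-k|>n$. By \eqref{norm}, $\|Q\|_{\ell_0}\le1/2$ and
$\|G_I\|_{\ell_0}\le Cne^{gn/10}\le K_0$.
\end{proof}

We form the clusters of $X_0$ as in Subsection~\ref{ssec:clusters}. The set $X_0$ may
have about $n$ points, and (A.3) is not available. The total degree is nevertheless
bounded independently of $n$.

\begin{lemma}\label{count}
For large $n$ we have $\sum_cm_c\le m$.
\end{lemma}

\begin{proof}
Let $N=n\ell_1$ and $I=[0,N)$. Since $2pr_0<\rho_0/2$, there are numbers $y_\pm$
with $\rho_0/2\le\pm y_\pm\le\rho_0$ such that the circles
$\operatorname{Im}z=y_\pm$ have distance at least $r_0$ from $X_0$. Let $\mathcal Z$
be the number of zeros of $f_I=\pm\det T_I$ between these circles. We estimate
$\mathcal Z$ from both sides.

The function $\Phi(y)=\int_\T\log|f_I(x+iy)|\,dx$ is convex, and by Jensen's formula
$2\pi\mathcal Z=\Phi'(y_+)-\Phi'(y_-)$. Thus, for fixed $0<t<y_0$ and large $n$,
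\[
 2\pi\mathcal Z\le\frac{\Phi(t)-\Phi(y_+)}{t-y_+}+\frac{\Phi(-t)-\Phi(y_-)}{t+y_-}.
\]
Since $|f_I|\le\|A_N\|$, we have $\Phi(\pm t)\le N(\lambda(\pm t)+o(1))$ as
$n\to\infty$. Lemma~\ref{zero} and Lemma~\ref{lem:T}(3) with $\eta=0$ give
\[
 \Phi(y_\pm)\ge N\lambda(y_\pm)-2d\log(C_0K_0)=N(\lambda(0)+o(1)).
\]
Letting first $n\to\infty$ and then $t\to0$ we find
$\limsup\mathcal Z/N\le\kappa(A)\le m$. So for large $n$
\begin{equation}\label{Zupper}
 \mathcal Z\le(m+\tfrac12)N .
\end{equation}

For the lower bound, merge the discs $|z-(\zeta-j\alpha)|\le r_0$, where
$\zeta\in X_0$ and $j\in I$, into pairwise disjoint discs $\Delta$. Their radii are
at most $Npr_0\le R_0/3$. Every point at which $I$ is resonant lies in the interior
of one of them. Hence $I$ is not resonant anywhere on the circles $\partial\Delta$.
Put
\[
 \cN_\Delta=\{(c,h):\ c\text{ relevant},\ h+J_c\subseteq I,\
 \Delta+h\alpha\subseteq D_c\}.
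\]
Suppose that $\cN_\Delta\ne\emptyset$. Then $\Delta\subset\T_{3pR_0}$ lies between
the two circles $\operatorname{Im}z=y_\pm$. The intervals $h+J_c$,
$(c,h)\in\cN_\Delta$, are disjoint, because
$\Delta\times(h+J_c)\subseteq h\cdot Z_c$. By Lemma~\ref{zero}, the hypotheses of
Lemma~\ref{split} hold on $\partial\Delta$ for these intervals and their
subintervals $h+S_c$. In \eqref{factor} the denominators have no zeros on $\Delta$,
and the holomorphic function $\det T_{I\setminus S}$ has a nonnegative winding
number. Consequently
\begin{equation}\label{local}
 \deg(f_I,\Delta)\ge\sum_{(c,h)\in\cN_\Delta}\deg(\det T_{J_c},\Delta+h\alpha).
\end{equation}

Now let $h+J_c\subseteq I$, and let $\zeta$ be one of the $m_c$ zeros of
$\det T_{J_c}$ in $D_c$. By (A.2), $J_c$ is resonant at $\zeta$. So $I$ is resonant
at $\zeta-h\alpha$, and this point lies in some $\Delta$. Lemma~\ref{cluster} shows
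that $\Delta+h\alpha\subseteq D_c$. Thus $\zeta$ is counted in the term $(c,h)$ of
\eqref{local}. For each $c$ there are at least $N-\ell_1$ such $h$. Summing over
$\Delta$ we get
\[
 \mathcal Z\ge(1-1/n)\,N\sum_cm_c .
\]
Together with \eqref{Zupper} this gives $\sum_cm_c<m+1$ for large $n$.
\end{proof}

We now fix $n$ so large that all of the above holds and $p\ge m$. We apply
Proposition~\ref{step} with $H_c=T_{J_c}$ and $K'=K_1/2$. It shows that $A$ satisfies
the Assumption with parameters $(\rho_1,r_1,\ell_1,K_1/2)$ and some data
$(X_1,\cC_1)$, where $|X_1|\le m$.

\subsection{Smooth perturbations}

Let $\cU=\{B:\|B-A\|_{C^{m,\theta}}<\delta\}$. We extend $B\in\cU$ to $\T_{y_0}$ as
$A+\tilde F$, where $F=B-A$. We take $\delta$ so small that $\|\tilde F\|\le1/2$
there and that the $B\in\cU$ have uniformly bounded inverses on $\T$.

\begin{proposition}\label{all}
If $\delta$ is small enough, then for every $B\in\cU$ and every $s\ge1$ the
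Assumption holds with parameters $(\rho_s,r_s,\ell_s,K_s)$ and data $(X_s,\cC_s)$,
depending on $B$, such that $|X_s|\le m$ and $\cC_{s+1}\subseteq\cC_s$.
\end{proposition}

\begin{proof}
By \eqref{norm}, the matrices $T_I(z)$ of $A$ and of $B$ differ by at most $C\delta$
in the norm $\|\cdot\|_{\ell_1}$. Let $C\delta\le1/K_1$. Then a Neumann series and
\eqref{rouche} give the case $s=1$, with the data of $A$.

Suppose the claim holds for $s$, and form the clusters of $X_s$. By
Lemma~\ref{degree}, $\sum_cm_c\le m$. For relevant $c$ let $x_c$ be the real part of
the center of $D_c$. Then $|z-x_c|\le4pR_s$ on $D_c$. We define $H_c(z)$ by
replacing each $\tilde F(z+j\alpha)$ in $T_{J_c}(z)$ by the polynomial
$F_{x_c+j\alpha}(z+j\alpha)$. By Lemma~\ref{taylor},
\[
 K_{s+1}\|H_c-T_{J_c}\|\le C\delta\,(4n^{22})^{m+\theta}\,r_s^{m+\theta}K_{s+1}
 \quad\text{on }D_c .
\]
Here
\[
 \log(r_s^{m+\theta}K_{s+1})=gn+q\big(s+1+m(s+2)^2-(m+\theta)(s+1)^2\big)
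\]
is bounded above in $s$, since $\theta>0$. So one choice of $\delta$ ensures
\eqref{approx} for all $s$. Proposition~\ref{step} gives the claim for $s+1$.
\end{proof}

\subsection{The H\"older bound}

Let $B,B'\in\cU$ and $\eta=\|B-B'\|_{C^0}\le1$. We use the operator and the data of
$B$, and we refer to the index in Proposition~\ref{all} as the \emph{level}. Let $s$
be large and $N=\ell_s^2$. For $x\in\T$ and $1\le t\le s$, let $\nu_t(x)$ be the
number of $j\in[0,N)$ such that $(x,j)$ is resonant at level $t$. Since $|X_t|\le m$,
\begin{equation}\label{mean}
 \int_\T\nu_t(x)\,dx\le2mNr_t .
\end{equation}

Fix $x$ with $\nu_s(x)=0$. By (A.1) there is an interval $I\subseteq[0,N)$ with
$|I|\ge N-2\ell_s$ which is admissible for $\{x\}$ at level $s$. It is then
admissible at all levels $t\le s$, and $\|G_I(x)\|\le K_s$. We claim that
\begin{equation}\label{sing}
 T_I(x)\text{ has at most }3d\,\ell_t\nu_t(x)\text{ singular values less than }1/K_t .
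\end{equation}
Indeed, by (A.1) we can partition $I$ into intervals which are admissible at level
$t$ and have length at most $3\ell_t$. Let $I'$ be the union of those which are not
resonant at level $t$. Then $|I\setminus I'|\le3\ell_t\nu_t(x)$, and (A.2) applies
to each component of $I'$. So $\|T_Iw\|\ge\|T_{I'}w\|\ge\|w\|/K_t$ for all $w$
supported in $I'$, and \eqref{sing} follows from the min-max principle.

We apply Lemma~\ref{lem:T}(3) with $M'_j=B'(x+j\alpha)$, and we use
$|f_I|\le\|M_{a',a}\|$. Passing from $I$ to $[0,N)$ changes the logarithms of the
norms of the products by at most $C\ell_s$. Sorting the singular values by
\eqref{sing}, we obtain
\[
 \log\frac{\|B'_N(x)\|}{\|B_N(x)\|}\le C\ell_s+2d\log(C_0K_s)+dN\eta K_1
 +3d\sum_{t=1}^{s-1}\ell_t\nu_t(x)\log(1+\eta K_{t+1}).
\]
By \eqref{mean}, the set where $\nu_s\ne0$ has measure at most $2mNr_s$. On it the
left-hand side is at most $CN$. Now integrate over $\T$, divide by $N$, and let
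$s\to\infty$. The quantities $\ell_s/N$, $N^{-1}\log K_s$, and $Nr_s$ tend to zero.
Using \eqref{mean} and $\log(1+y)\le y^\beta/\beta$ we arrive at
\[
 L_1(B')-L_1(B)\le dK_1\eta+\frac{6dm}{\beta}\,\eta^\beta
 \sum_{t=1}^\infty\ell_tr_tK_{t+1}^\beta .
\]
The logarithm of the $t$th term of the series is $-(1-\beta m)qt^2+O(t\log t)$. So
the series converges for $\beta<1/m$. Exchanging $B$ and $B'$ we get \eqref{holder}.

In particular $L_1$ is continuous on $\cU$. Since $L_1+L_2$ is upper semicontinuous,
$L_1-L_2$ is lower semicontinuous on $\cU$. It is positive at $A$, and hence on all
of $\cU$ once $\delta$ is decreased. Theorem~\ref{main} is proved. \qed

\section{Proof of Theorem~\ref{schr}}

\subsection{Subcritical cocycles}

An analytic $\SL(2,\R)$-cocycle $A$ is \emph{subcritical} if $L_1(A(\cdot+iy))=0$
for all small $y$. A \emph{conjugate} of a cocycle $B$ is a cocycle
$W(x+\alpha)B(x)W(x)^{-1}$, where $W:\T\to\mathrm{PSL}(2,\R)$ is continuous.
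Conjugation preserves the exponent and uniform hyperbolicity. We use three known
results.
\begin{enumerate}
\item[(a)] For a dense set of analytic potentials $v$, and for every $E\in\Sigma_v$,
either $L(E,v)>0$ or $A^{E,v}$ is subcritical \cite{A15}.
\item[(b)] A subcritical cocycle has conjugates, by analytic maps $W$, which converge
to a constant in $\SL(2,\R)$ uniformly on a fixed complex strip \cite{A23}.
\item[(c)] For Diophantine $\alpha$, every constant in $\SL(2,\R)$ has an open
neighborhood in $C^\infty(\T,\SL(2,\R))$ in which each cocycle has a sequence of
conjugates converging uniformly to a constant \cite{CCYZ}.
\end{enumerate}

\begin{lemma}\label{sub}
There is an open set $\cO_0\subseteq C^\infty(\T,\SL(2,\R))$ which contains all
subcritical cocycles and whose members are uniformly hyperbolic or have exponent
zero. The exponent is continuous on $\cO_0$.
\end{lemma}

\begin{proof}
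Let $\cO_0$ consist of the cocycles which some analytic $W$ conjugates into one of
the neighborhoods in (c). This set is open, and by (b) it contains the subcritical
cocycles. Each $B\in\cO_0$ has conjugates which converge uniformly to a constant. If
the constant is hyperbolic, then $B$ is uniformly hyperbolic, as this is a $C^0$-open
property. Otherwise $L_1(B)=0$ by upper semicontinuity. The exponent is continuous at
uniformly hyperbolic cocycles. Being nonnegative and upper semicontinuous, it is also
continuous at its zeros.
\end{proof}

\subsection{Proof of (1)}

Let $\cO_+$ be the union of the open set from Corollary~\ref{generic} and the set of
smooth uniformly hyperbolic cocycles. It is open, and $L_1$ is positive and
continuous on it. We define
\[
 \cV=\{v\in C^\infty(\T,\R):\ A^{E,v}\in\cO_+\cup\cO_0\text{ for all }E\in\R\}.
\]
For $|E|>2+\|v\|_{C^0}$ the cocycle $A^{E,v}$ is uniformly hyperbolic. So, locally in
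$v$, only a compact set of energies matters, and $\cV$ is open. By
Corollary~\ref{generic} and Lemma~\ref{sub} it contains the potentials in (a), and
hence it is dense. As $L_1$ is continuous on $\cO_+\cup\cO_0$, we obtain (1).

\subsection{Proof of (2)}

Let $v\in\cV$ and $E\in\Sigma_v$. Then $A^{E,v}$ is not uniformly hyperbolic. Thus it
lies in $\cO_0$ if and only if $L(E,v)=0$, and in $\cO_+$ if and only if $L(E,v)>0$.
The two sets in (2) are therefore complementary and relatively open in the compact
set $\Sigma_v$. So both are compact. \qed

\begin{thebibliography}{99}

\bibitem{A11}
A.~Avila, \emph{Density of positive Lyapunov exponents for $\SL(2,\R)$-cocycles},
J. Amer. Math. Soc. \textbf{24} (2011), 999--1014.

\bibitem{A15}
A.~Avila, \emph{Global theory of one-frequency Schr\"odinger operators},
Acta Math. \textbf{215} (2015), 1--54.

\bibitem{A23}
A.~Avila, \emph{KAM, Lyapunov exponents, and the spectral dichotomy for typical
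one-frequency Schr\"odinger operators}, arXiv:2308.11071.

\bibitem{AJS}
A.~Avila, S.~Jitomirskaya, and C.~Sadel, \emph{Complex one-frequency cocycles},
J. Eur. Math. Soc. \textbf{16} (2014), 1915--1935.

\bibitem{AK}
A.~Avila and R.~Krikorian, \emph{Monotonic cocycles},
Invent. Math. \textbf{202} (2015), 271--331.

\bibitem{Bochi}
J.~Bochi, \emph{Genericity of zero Lyapunov exponents},
Ergodic Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

\bibitem{B00}
J.~Bourgain, \emph{H\"older regularity of integrated density of states for the almost
Mathieu operator in a perturbative regime},
Lett. Math. Phys. \textbf{51} (2000), 83--118.

\bibitem{BG}
J.~Bourgain and M.~Goldstein, \emph{On nonperturbative localization with
quasi-periodic potential}, Ann. of Math. (2) \textbf{152} (2000), 835--879.

\bibitem{BJ}
J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for
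quasiperiodic operators with analytic potential},
J. Statist. Phys. \textbf{108} (2002), 1203--1218.

\bibitem{BrG}
Yu.~A. Brudnyi and M.~I. Ganzburg, \emph{On an extremal problem for polynomials in
$n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 344--355.

\bibitem{CCYZ}
A.~Cai, C.~Chavaudret, J.~You, and Q.~Zhou, \emph{Sharp H\"older continuity of the
Lyapunov exponent of finitely differentiable quasi-periodic cocycles},
Math. Z. \textbf{291} (2019), 931--958.

\bibitem{CSZ}
H.~Cao, Y.~Shi, and Z.~Zhang, \emph{Anderson localization and H\"older continuity of
the integrated density of states for analytic quasiperiodic Schr\"odinger operators},
arXiv:2603.07180.

\bibitem{CGYZ}
H.~Cheng, L.~Ge, J.~You, and Q.~Zhou, \emph{Global rigidity for ultra-differentiable
quasiperiodic cocycles and its spectral applications},
Adv. Math. \textbf{409} (2022), 108679.

\bibitem{GWYZ}
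L.~Ge, Y.~Wang, J.~You, and X.~Zhao, \emph{Transition space for the continuity of the
Lyapunov exponent of quasiperiodic Schr\"odinger cocycles}, arXiv:2102.05175.

\bibitem{GS01}
M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density of
states for quasi-periodic Schr\"odinger equations and averages of shifts of
subharmonic functions}, Ann. of Math. (2) \textbf{154} (2001), 155--203.

\bibitem{GS08}
M.~Goldstein and W.~Schlag, \emph{Fine properties of the integrated density of states
and a quantitative separation property of the Dirichlet eigenvalues},
Geom. Funct. Anal. \textbf{18} (2008), 755--869.

\bibitem{HS}
R.~Han and W.~Schlag, \emph{Avila's acceleration via zeros of determinants, and
applications to Schr\"odinger cocycles}, arXiv:2212.05988.

\bibitem{HSY}
R.~Han, W.~Schlag, and F.~Yang, \emph{Cantor spectrum at a fixed Diophantine
frequency}, arXiv:2611.31904.

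\bibitem{J}
R.~A. Johnson, \emph{Exponential dichotomy, rotation number, and linear differential
operators with bounded coefficients},
J. Differential Equations \textbf{61} (1986), 54--78.

\bibitem{Klein}
S.~Klein, \emph{Anderson localization for the discrete one-dimensional quasi-periodic
Schr\"odinger operator with potential defined by a Gevrey-class function},
J. Funct. Anal. \textbf{218} (2005), 255--292.

\bibitem{PR}
A.~Parusi\'nski and A.~Rainer, \emph{A new proof of Bronshtein's theorem},
J. Hyperbolic Differ. Equ. \textbf{12} (2015), 671--688.

\bibitem{WY13}
Y.~Wang and J.~You, \emph{Examples of discontinuity of Lyapunov exponent in smooth
quasiperiodic cocycles}, Duke Math. J. \textbf{162} (2013), 2363--2412.

\bibitem{WY18}
Y.~Wang and J.~You, \emph{Quasi-periodic Schr\"odinger cocycles with positive
Lyapunov exponent are not open in the smooth topology},
Comm. Math. Phys. \textbf{362} (2018), 801--826.

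\bibitem{WZ}
Y.~Wang and Z.~Zhang, \emph{Uniform positivity and continuity of Lyapunov exponents
for a class of $C^2$ quasiperiodic Schr\"odinger cocycles},
J. Funct. Anal. \textbf{268} (2015), 2525--2585.

\bibitem{XZ}
J.~Xu and S.~Zhang, \emph{Energy discontinuity of the Lyapunov exponent for
quasiperiodic Schr\"odinger operators with Gevrey potentials}, arXiv:2610.32623.

\bibitem{YY}
J.~Ye and J.~You, \emph{Sharpness of the acceleration-dependent H\"older exponent for
the integrated density of states}, arXiv:2611.15014.

\end{thebibliography}

\end{document}
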